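# Automorphy of symmetric powers of elliptic curves over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve without complex multiplication over a CM or totally real number field $F$. We show that every symmetric power of $E$ is automorphic over $F$ itself. In particular $E$ is modular, and all its symmetric power $L$-functions are entire.

## 1. Introduction

In this paper we remove the word "potentially" from [ACC+, Theorem 1.0.1], which says that the symmetric powers of an elliptic curve over a CM field become automorphic over some finite extension.

**Theorem 1.0.1.** *Let $F$ be a CM or totally real field, let $E/F$ be an elliptic curve without complex multiplication, and let $n\ge1$. There is a cuspidal, regular algebraic automorphic representation $\Pi$ of $\mathrm{GL}_{n+1}(\mathbf A_F)$ of weight $0$ such that $r_\iota(\Pi)\cong\mathrm{Sym}^nH^1(E_{\overline F},\overline{\mathbf Q}_p)$ for all $p$ and $\iota$.*

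The local factors match at every finite place (see §1.2). Curves with complex multiplication are covered by Deuring's theorem, so we obtain the following.

**Corollary 1.0.2.** *Every elliptic curve $E$ over a CM or totally real field is modular. If $E$ has no complex multiplication, then $L(\mathrm{Sym}^nE,s)$ is entire and satisfies a functional equation for every $n\ge1$.*

Over imaginary CM fields, modularity was proved in [AKT] and [CN] under conditions on $E[3]$ or $E[5]$. For modular $E$, the cases $n\le4$ follow from the work of Gelbart–Jacquet, Kim–Shahidi and Kim, and Newton and Thorne [NT2] treat all $n$ when $F$ is totally real. The extensions of [ACC+] in [BCGNT] and [Ma] allow other weights, but their conclusions about symmetric powers remain potential.

The proof uses the curve $E$, and not only its Galois representations. It does not apply to the abstract compatible systems of [ACC+, Theorem 7.1.11], or to other number fields.

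### 1.1. A brief overview of the argument

We join $E$ by a chain of congruences to a curve defined over $\mathbf Q$, using only solvable CM extensions of $F$. Most members of the chain are hypergeometric systems $\mathcal H(a,b;t)$. Changing the $l$-primary parts of $a,b$ gives a congruence modulo $l$, as in Darmon's work [Da].

Since $E$ has parameters $(\frac1{12},\frac5{12})$, we must use $l=2,3$, where the symmetric powers are residually reducible. We therefore prove a lifting theorem with no condition on the residual image (Theorem 3.1.1). Its outline is that of the functoriality lifting theorem of [NT1]; for patching near a characteristic zero point, see also [Pa] and [Th]. Two further ingredients are needed.

First, $F(\mu_{p^\infty})$ has $p$-cohomological dimension one, so two congruent representations can be joined by a family over that field. We descend the family approximately to a number field, and correct it by a Newton iteration in the style of [FKP]. Second, Frobenius is residually trivial at our Taylor–Wiles places, so the usual complexes have unbounded rank. We replace them by isogenous complexes of bounded rank. The local-global compatibility that we need is proved in §2, following [ACC+], [CN] and [AHTW].

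Theorem 3.1.1 cannot change the set of places of toric reduction. We change this set at large primes, by Ihara avoidance. Combined with the transformations of Gauss and Kummer, this replaces $E$ by a curve with a point of order $3$. Those curves are all congruent modulo $3$, and an argument with units connects them to each other.

I have an unverified recollection that a 2026 preprint of OpenAI switches primes through cyclic covers of curves to treat $n=1$ over imaginary quadratic fields. I claim no priority for that idea or for the case $n=1$.

### 1.2. Notation

We use the conventions of [ACC+, §§1.2, 2]. We write $\mathcal O$ for the integers of a finite extension of $\mathbf Q_p$, enlarged when convenient, with uniformizer $\varpi$ and residue field $k$. We fix $n\ge1$ and put $m=n+1$. A *solvable base change* replaces an imaginary CM field by a finite solvable CM extension. The normal closure of $F/\mathbf Q$ is $\widetilde F$.

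A *geometric system* is a finite order twist of a rank two compatible system $\mathcal R=\{\rho_\lambda\}$ cut out of the $H^1$ of an abelian variety by a field of endomorphisms, with Hodge–Tate weights $\{0,1\}$ at every embedding. Its Weil–Deligne representations are pure.

The system is *toric* at $v$ if the monodromy operator at $v$ is non-zero. In that case it is strongly irreducible. If $v$ and $\lambda$ have the same residue characteristic, $\rho_\lambda$ is *ordinary* at $v$ if an open subgroup of inertia fixes a non-zero vector. Toric implies ordinary. The *type* of $\rho_\lambda$ at $v$ records whether it is toric and, when this makes sense, whether it is ordinary.

For strongly irreducible $\mathcal R$, let $\mathbf A(\mathcal R)$ be the assertion that $\mathrm{Sym}^n\mathcal R$ is attached to a cuspidal $\Pi$ of weight $0$. Its truth is unaffected by finite order twists and by solvable base change [ACC+, Proposition 6.5.13]. If it holds, then $\mathrm{rec}^T(\Pi_v)$ is the Weil–Deligne representation of $\mathrm{Sym}^n\mathcal R$ at every finite $v$. Indeed, the two have the same semisimplification by [Va], and both are generic.

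## 2. Local-global compatibility, $l=p$

### 2.1. Statements

Let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits. Assume that each $p$-adic place $\bar v$ of $F^+$ has a companion $\bar v'\neq\bar v$ such that the remaining $p$-adic places have total degree greater than $\frac12[F^+:\mathbf Q]$. Let $S$ satisfy the hypotheses of [ACC+, Theorem 2.3.5], and fix a rational prime $p_0$, prime to $S$, which splits completely in $F$.

Let $\widetilde G=U(m,m)$, with Siegel parabolic $P=GU$, and put $d=m^2[F^+:\mathbf Q]$. Let $\mathbb T$ be the profinite completion of $\widetilde{\mathbf T}^S$. It acts on the cohomology of the spaces $X_K$ for $\mathrm{GL}_m$ through the Satake transform.

Let $J_{\bar v}\subset\mathbb T$ be the common kernel of the eigensystems of the cohomological cusp forms on $\widetilde G$ which are unramified outside $S$, and have trivial weight and Iwahori level at $\bar v$. Put $J=\sum_{\bar v|p}J_{\bar v}$.

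Let $\Delta$ be the operator denoted $M\Delta$ in [AHTW, §2.2]. It is a non-zero integer multiple of $\prod_{w|p_0}\prod_{i\ne j}(X_{w,i}/X_{w,j}-p_0)$, where the $X_{w,i}$ are the Satake parameters. For $\gamma\in G_F$, choose a limit point $t(\gamma)\in\mathbb T$ of operators $\widetilde T_{w,1}$ with $\mathrm{Frob}_w\to\gamma$ in $G_{F,S}$. Given $\gamma_0,\dots,\gamma_{2m-2}\in G_F$, put
$$g=\Delta\cdot\sum_{\sigma\in S_{2m-2}}\mathrm{sgn}(\sigma)\,t(\gamma_{\sigma(1)}\cdots\gamma_{\sigma(2m-2)}\gamma_0).$$

**Proposition 2.1.1.** *There is an integer $c=c(m,F)$ such that $(gJ)^c$ kills $H^*(X_K,\mathcal O/\varpi^M)$, for every $M$ and every good $K$ which is hyperspecial outside $S$ and Iwahori above $p$.*

Let $R$ be an $\mathcal O$-algebra of finite cardinality and $\tau:G_F\to R$ a continuous class function. Put $\tilde\tau(\gamma)=\tau(\gamma)+\epsilon^{1-2m}(\gamma)\tau(c\gamma^{-1}c)$. We call $\tau$ *semistable* if, at each $v|p$, the $R$-span of the right translates of $\tilde\tau$ is a subquotient of a lattice in a semistable representation with weights in $[0,2m-1]$. This property passes to quotient rings, finite products, and subrings containing the values of $\tau$.

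If $R$ is a $\mathbf T^S$-algebra in which $J$ vanishes and $\tau(\mathrm{Frob}_w)=T_{w,1}$, then $\tau$ is semistable. Indeed, by compactness $\mathbb T\to R$ factors through the Hecke algebra of finitely many of the cusp forms defining $J_{\bar v}$, and [ACC+, Theorem 2.3.3] applies to them.

### 2.2. The degree shifting argument

*Proof of Proposition 2.1.1.* Fix $\bar v$, and allow all good levels which are Iwahori at $\bar v$ and hyperspecial outside $S$. Call a module *negligible* if it is killed by a power of $gJ_{\bar v}$ bounded in terms of $m$ and $F$.

*The boundary of $X_K$.* We claim that its cohomology, at any level in $S$ and with any coefficients, is killed by a bounded power of $g$. Stratify the boundary and apply the Leray, Hochschild–Serre and Künneth spectral sequences, as in the proof of [ACC+, Theorem 2.4.2]. This reduces us to the cohomology of groups $\mathrm{GL}_a$ with $a<m$ and constant coefficients.

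By [Sc, Corollary V.4.4], $t(\gamma)$ then acts, modulo a nilpotent ideal of bounded exponent, as a sum of traces of determinants of dimension less than $m$. By the Amitsur–Levitzki identity, the alternating sum in $g$ vanishes for every such determinant over a field. It is therefore nilpotent for the universal such determinant of a free group. This proves the claim.

*The middle degree.* Let $\tilde\lambda$ be zero except at one embedding above $\bar v'$, where its entries are very large and rapidly decreasing. Then $H^*(\widetilde X,\mathcal V_{\tilde\lambda})[1/p]$ is cuspidal. Indeed, an Eisenstein contribution involves a cusp form on some $\mathrm{GL}_a(\mathbf A_F)$ (see the proof of [ACC+, Theorem 2.4.11]). At each embedding, the weight of its central character is the difference between the sums of two disjoint $a$-element sets of entries of $\tilde\lambda+\rho$. Our choice prevents this from being independent of the embedding.

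By [AHTW, Theorem 2.2.2], a bounded power of $\Delta$ kills $H^{<d}$ and $H^{>d}_c$, with coefficients $\mathcal O/\varpi^M$, of the Shimura variety of which $\widetilde X$ is a union of components. Hochschild–Serre and duality extend this to $\mathcal V_{\tilde\lambda}/\varpi^M$. Hence the torsion in $H^d(\widetilde X,\mathcal V_{\tilde\lambda})$ and the group $H_c^{d+1}(\widetilde X,\mathcal V_{\tilde\lambda})$ are negligible. It follows that $H^d(\partial\widetilde X,\mathcal V_{\tilde\lambda})$ is negligible.

The image of this group in $H^d(\widetilde X^P,\mathcal V_{\tilde\lambda})$ contains the image of $H^d_c$, and the boundary of $\widetilde X^P$ fibres over boundaries of spaces $X_K$. So $H^d(\widetilde X^P,\mathcal V_{\tilde\lambda})$ is negligible as well.

*Degrees $q\ge\lfloor d/2\rfloor$.* We use descending induction on $q$. The spectral sequence
$$H_a(K/K',H^{i+a}(X_{K'},V))\Rightarrow H^i(X_K,V)$$
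shows that cohomology in degrees greater than $q$ is negligible for all coefficients on which $K_{\bar v}$ acts trivially. It also reduces us to the case where $K$ is a principal congruence subgroup away from $\bar v$, of level divisible by $p^M$ at the other $p$-adic places.

Let $U_0$ be the product of the level subgroups in $U$ at the $p$-adic places other than $\bar v,\bar v'$. The proof of [ACC+, Theorem 4.2.1], up to and including its claim (1), is valid for all $p$. It exhibits $R\Gamma(X_K,R\Gamma(U_0,\mathcal O)\otimes\mathcal V_\lambda)$ as an equivariant summand of $R\Gamma(\widetilde X^P,\mathcal V_{\tilde\lambda})$. Consider its spectral sequence
$$E_2^{a,b}=H^a(X_K,\wedge^bU_0^\vee\otimes\mathcal V_\lambda),$$
and put $j=d-q$. By our assumption on $F$, we have $j\le\operatorname{rank}U_0$.

Modulo $\varpi^M$ the spectral sequence degenerates. Indeed, the classes in $\mathrm{Hom}(U_0,\mathcal O/\varpi^M)$ extend to $U_0\rtimes K$, and they generate the cohomology of $U_0$. Integrally, $E_\infty^{q,j}$ is negligible, and so are the targets of the differentials leaving $E^{q,j}$. The image of $E_2^{q,j}$ in its analogue modulo $\varpi^M$ is therefore negligible. The cokernel embeds in $E_2^{q+1,j}$, so is negligible too. The analogue modulo $\varpi^M$ is a non-empty sum of copies of $H^q(X_K,\mathcal O/\varpi^M)$, which completes the induction.

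*The remaining degrees.* Poincaré duality, composed with the transpose-inverse automorphism, identifies the dual of $H^q(X_K)$ Hecke-equivariantly with $H_c^{d-1-q}(X_{{}^tK})$. The latter is negligible by the above. ∎

## 3. Automorphy lifting theorems

### 3.1. Statements

Let $F$ be an imaginary CM field. Let $\rho,\rho'$ be $p$-adic members of strongly irreducible geometric systems $\mathcal R,\mathcal R'$, and suppose that $\bar\rho^{\rm ss}$ and $\bar\rho'^{\rm ss}$ are twists of each other.

**Theorem 3.1.1.** *If $\rho$ and $\rho'$ have the same type at every finite place, then $\mathbf A(\mathcal R)\Leftrightarrow\mathbf A(\mathcal R')$.*

**Theorem 3.1.2.** *Suppose that $p>2n+3$ and that $\bar\rho(G_{\widetilde F})$ contains a conjugate of $\mathrm{SL}_2(\mathbf F_p)$. Suppose that $\rho$ and $\rho'$ are both ordinary at all $v|p$, or both non-ordinary at all $v|p$. Then $\mathbf A(\mathcal R)\Leftrightarrow\mathbf A(\mathcal R')$.*

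A finite order character becomes a square after a solvable base change. So, after twisting and base change, we may assume that both determinants are $\epsilon^{-1}$, and that $\rho,\rho'$ take values in $\mathrm{GL}_2(\mathcal O)$ with the same reduction $\bar\rho$.

Let $S_0$ consist of the $p$-adic places and the ramified places. We may also assume that, at each $v\in S_0$, $\bar\rho$ is trivial and $\rho,\rho'$ are semistable, and that they are extensions of $\epsilon^{-1}$ by $1$ where they are toric. Put $r=\mathrm{Sym}^n\rho$ and $r'=\mathrm{Sym}^n\rho'$, and suppose that $r\cong r_\iota(\Pi)$.

### 3.2. Taylor–Wiles places

Put $\delta=\prod_{i\ne j}(X_i-X_j)$. For $e\ge1$, put
$$\Lambda_1=\mathcal O[X_1^{\pm1},\dots,X_m^{\pm1},y,w_1,\dots,w_m]/(\delta y-\varpi^e).$$

Let $v$ be a place with $q_v\equiv1\bmod p^{2N}$. Choose a Frobenius lift $\sigma_v$ and a generator $\tau_v$ of tame inertia. Let $I\subset G_v=\mathrm{GL}_m(F_v)$ be the Iwahori subgroup and $I_1$ its maximal subgroup of pro-order prime to $p$. Write $\mathcal K,\mathcal I,\mathcal I_1$ for the compact inductions of $\mathcal O$ from $\mathrm{GL}_m(\mathcal O_{F_v}),I,I_1$.

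The operators $t_{v,i}(\gamma)$ of [ACC+, §2.2] generate a commutative algebra $\mathcal T$ acting on $\mathcal I_1$. It acts on $\mathcal I$ through $\mathcal X=\mathcal O[X_i^{\pm1}]$, where $X_i=t_{v,i}(\sigma_v)$, and $Z=\mathcal X^{S_m}$ is the spherical Hecke algebra. Given $\kappa$, we map $\mathcal T$ to $\Lambda_1/\varpi^{2N}$ by $t_{v,i}(\sigma_v)\mapsto X_i$ and $t_{v,i}(\tau_v)\mapsto1+\varpi^{\kappa+1}w_i$.

**Lemma 3.2.1.** *There is $\kappa=\kappa(e,m)$ such that, whenever $N>\kappa$, there is a $\Lambda_1[G_v]$-module $\mathcal L_v$, flat over $\mathcal O/\varpi^N$, with the following properties.*

1. *There are maps in both directions between $\mathcal L_v$ and $\mathcal I_1\otimes^{\mathbf L}_{\mathcal T}\Lambda_1/\varpi^N$ whose composites are $\varpi^\kappa$.*
2. *After derived reduction modulo $\varpi$, or modulo $(w_1,\dots,w_m)$, the module $\mathcal L_v$ becomes isomorphic to $\mathcal K\otimes_Z^{\mathbf L}\Lambda_1/\varpi^N$.*

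*Proof.* We first show that $\mathcal I/\varpi$, and hence its submodule $\mathcal K/\varpi$, has no $\delta$-torsion. View a non-zero $f\in k[G_v/I]$ as a function on an orbit in the extended building. Take a point $x$ of its support at maximal distance from a base point, and prolong the geodesic through $x$ to a ray. The Busemann function of this ray takes its value at $x$ nowhere else on the support. It is invariant under the unipotent radical $V$ of some Borel subgroup, so $f$ has non-zero image in $k[V\backslash G_v/I]$. This module is free of rank one over the Iwahori–Hecke algebra $\mathcal H_I\otimes k$; the proof of [HKP, Lemma 1.6.1] only requires $q_v$ to be invertible. It is therefore torsion-free over $Z/\varpi$.

Thus $\delta y-\varpi^e$ remains injective modulo $\varpi$. It follows that $L=\mathcal K\otimes_Z\Lambda_1$ and $Y_0=\mathcal I\otimes_{\mathcal X}\Lambda_1$ are $\mathcal O$-flat, that $Y=\mathcal I_1\otimes_{\mathcal T}\Lambda_1/\varpi^{2N}$ is flat over $\mathcal O/\varpi^{2N}$, and that the higher Tor groups vanish.

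The natural map $\mathcal K\otimes_Z\mathcal X\to\mathcal I$ induces, on $I$-invariants, a map of free $\mathcal X$-modules of rank $m!$. Modulo $q_v-1$ it is
$$\mathcal X\otimes_Z\mathcal X\to\mathcal X\rtimes S_m,\qquad x\otimes x'\mapsto x\Big(\sum_ww\Big)x'.$$
The determinant of this last map divides a power of $\delta$ depending only on $m$. Both representations are generated by their $I$-invariants. After inverting $1+\varpi\Lambda_1$, the adjugate map therefore gives $\varpi^\kappa Y_0\subset L\subset Y_0$, with $\kappa=\kappa(e,m)$.

Now $Y/\varpi^{\kappa+1}=Y_0/\varpi^{\kappa+1}$. Let $L'\subset Y$ be the inverse image of the image of $L$, and put $\mathcal L_v=L'/\varpi^NL'$. Flatness and (1) follow from $\varpi^\kappa Y\subset L'\subset Y$. We have $L'/\varpi=L/\varpi$. In particular the $w_i$ form a regular sequence on $\mathcal L_v$. The natural map $\mathcal L_v/(w)\to L/(\varpi^N,w)$ is an isomorphism because it is one modulo $\varpi$. ∎

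### 3.3. Galois deformation theory

**Lemma 3.3.1.** *Let $\varrho:H\to\mathrm{GL}_a(R)$ be a representation and $g_0\in H$. Let $H_0\subset H$ be a subgroup whose image spans an $R$-module containing $\pi M_a(R)$, where $\pi\in R$. Let $D$ be an $R$-module and $\xi:H\to M_a(D)$ a cocycle with $\operatorname{tr}(\xi(\gamma)\varrho(\gamma))=0$ for all $\gamma\in g_0H_0$. Then $\pi^3\xi|_{H_0}$ is a coboundary.*

*Proof.* Extend $\partial\gamma=\xi(\gamma)\varrho(\gamma)$ to a derivation of $R[H]$. If $u\in R[H_0]$ and $\varrho(u)=0$, then $\operatorname{tr}(\varrho(g_0\gamma)\partial u)=0$ for all $\gamma\in H_0$. Hence $\pi\partial u=0$, and $\partial'=\pi\partial$ descends to $\varrho(R[H_0])$. Let $e_{ij}$ be $\pi$ times the matrix units, and put $X=\sum_i\partial'(e_{i1})e_{1i}$. Expanding $\sum_i\partial'(ue_{i1})e_{1i}$ in two ways gives $\pi^2\partial'u=Xu-uX$. ∎

**Proposition 3.3.2.** *After a solvable base change, $F$ satisfies the assumptions of §2.1, and there exist an integer $e$ and a complete Noetherian local domain $A$ with two $\mathcal O$-points $z,z'$, with the following property.*

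*For any finite $S\supset S_0$, there is an integer $h$ such that for all large $N$ we can find:*

- *a set $Q_N$ of $h$ places of degree one, outside any given finite set, with $q_v\equiv1\bmod p^{2N}$;*
- *a representation $\rho_N:G_{F,S\cup Q_N}\to\mathrm{GL}_2(A/\mathfrak m_A^N)$;*
- *for each $v\in Q_N$, a homomorphism $\Lambda_1\to A/\mathfrak m_A^N$ taking $X_i-1$, $y$ and $w_i$ into the maximal ideal.*

*These satisfy the following conditions.*

1. *At $z$ and $z'$, the $w_i$ vanish and $\rho_N$ specializes to $\rho$ and $\rho'$ modulo $\varpi^N$.*
2. *The trace of $\mathrm{Sym}^n\rho_N$ is semistable.*
3. *For $v\in Q_N$, its value at $\sigma_v^a\tau_v^b$ is $\sum_iX_i^a(1+\varpi^{\kappa+1}w_i)^b$.*
4. *The classes in $H^1(G_{F,S},\operatorname{ad}r(1)/\varpi^M)$ which vanish at $Q_N$ form a group whose order is bounded independently of $M\le N$.*

*Proof.* **A family over $F(\mu_{p^\infty})$.** For $v\in S_0$, consider the lifts of $\bar\rho|_{G_{F_v}}$ with determinant $\epsilon^{-1}$ of the following kind. If $\rho$ is toric at $v$, take all extensions of $\epsilon^{-1}$ by $1$. Otherwise, take the crystalline lifts with weights $\{0,1\}$ which have the type of $\rho$.

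In each case the generic fibre is smooth and geometrically connected. In the toric case it is a bundle of open polydiscs over $\mathbf P^1$. For the other cases, see [Ki1, Corollary 2.5.16] and [Ge, Proposition 2.3], and [Ki2, §§2.3–2.4] when $p=2$.

Let $A_0$ be the completed tensor product of the corresponding reduced flat rings and $\mathcal O[[s]]$, with universal local lifts $\rho_v$. The representations $\rho,\rho'$, together with $s=0,\varpi$, define points $z,z'$ of $A_0$. Let $\mathfrak i_0$ be their common kernel, so that $A_0/\mathfrak i_0=\mathcal O\times_k\mathcal O$.

The group $H=G_{F(\mu_{p^\infty})}$ has $p$-cohomological dimension at most one. Hence $(\rho,\rho')|_H$ lifts to $\rho_H:H\to\mathrm{SL}_2(A_0)$. By strong irreducibility, we can choose $g_0,u_1,u_2\in H\cap\ker\bar\rho$ so that the following two analytic functions on the generic fibre of $A_0$ are non-zero at $z$ and $z'$:
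$$\delta_0=\delta(\text{eigenvalues of }\mathrm{Sym}^n\rho_H(g_0)),\qquad\det[\log\rho_H(u_1),\log\rho_H(u_2)].$$

The complement of their zero loci is connected [Co], so it contains a connected affinoid through $z$ and $z'$. Adjoin an eigenvalue of $\rho_H(g_0)$ and take an irreducible component. We obtain an affinoid domain $\mathcal A$ with points above $z$ and $z'$. At each of its points, $\rho_H$ is absolutely irreducible on every open subgroup of $H$.

Let $A$ be the closed $A_0$-subalgebra of $\mathcal A$ generated by finitely many topologically nilpotent elements. By taking enough of them we arrange the following, in order.

- The ideal $\mathfrak m_{A_0}A$ is nilpotent modulo $\varpi$, and $A$ contains the eigenvalues of $\rho_H(g_0)$.
- We have $\varpi^e\in\delta_0\mathfrak m_A$ for some $e$.
- The elements of $\rho_H(H)$ which are $1$ modulo $\varpi^{e+1}$ span a module containing $\pi M_2(A)$, for some power $\pi$ of $\varpi$.

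Define $b$ by $(\varpi^{b-1})=(8\pi^5)$. Choose $j_0$ so that $\varpi^{j_0}$ is divisible by $p^2\varpi^{e+\kappa+3b}$. These constants are fixed before the base change that we now make. Let $\mathfrak i\subset A$ be the common kernel of $z$ and $z'$.

**Descent to a number field.** By the Artin–Rees lemma, $(\mathfrak i_0\cap\mathfrak m_{A_0}^a)A\subset\varpi^{j_0}\mathfrak i$ for some $a$. The representation $\rho_H\bmod\mathfrak m_{A_0}^a$ has finite image, so it extends to $G_{F_1}$ for a finite layer $F_1\subset F(\mu_{p^\infty})$. Enlarging $F_1$, we may assume that it has determinant $\epsilon^{-1}$ and agrees with $(\rho,\rho')$ modulo $\mathfrak i_0+\mathfrak m_{A_0}^a$. The two then glue to a representation over $A_0/(\mathfrak i_0\cap\mathfrak m_{A_0}^a)$.

Make a further solvable base change, preserving the image of $H$ modulo $\mathfrak m_{A_0}^a$. We can arrange that the assumptions of §2.1 hold, that the glued representation is unramified outside $S_0$, and that at $v\in S_0$ both it and $\rho_v$ are trivial modulo $\mathfrak m_{A_0}^a$. Renaming the field, we have a representation
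$$\varrho:G_{F,S_0}\to\mathrm{GL}_2(A/\varpi^{j_0}\mathfrak i)$$
which lifts $(\rho,\rho')$ and agrees with $\rho_v$ at each $v\in S_0$. Let $H_0$ be the kernel of $\varrho\bmod\varpi^{e+1}$ in the new group $H$. Replace $g_0$ by an element of the new $H$ with the same image modulo $\varpi^{j_0}$.

**Choice of places.** For a $2\times2$ matrix $X$, put $X^\natural=2X-\operatorname{tr}X$. The Tate dual of $\mathfrak{sl}_2(\mathfrak i/\varpi^b\mathfrak i)$ is $W=(M_2/\text{scalars})\otimes D(1)$, where $D$ is the Pontryagin dual of $\mathfrak i/\varpi^b\mathfrak i$. For any module $D$ the invariants $W^{H_0}$ are killed by $2\pi$.

Consider the classes $\xi\in H^1(G_{F,S},W)$ such that
$$\operatorname{tr}(\xi(\gamma)\varrho(\gamma)^\natural)=0\tag{3.3.3}$$
for all $\gamma\in g_0H_0$. Lemma 3.3.1 applies to $\xi^\natural$, so inflation-restriction shows that these classes are killed by $4\pi^4$. The $A$-module $H^1(G_{F,S},W)$ is Artinian, so finitely many elements $\gamma$ cut out the same submodule.

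Likewise, consider the classes in $H^1(G_{F,S},\operatorname{ad}r(1)\otimes\mathbf Q_p/\mathbf Z_p)$ which vanish on the closed subgroup generated by each $\gamma\in g_0H_0$. By the lemma, they come from $H^1(G_F/H_0,\mathcal O(1)\otimes\mathbf Q_p/\mathbf Z_p)$ up to bounded torsion, and this group is finite. Again finitely many $\gamma$ suffice. Let $g_1,\dots,g_h\in g_0H_0$ serve both purposes.

Given $N$, choose an $\mathcal O$-flat quotient $B$ of $A$, finite over $\mathcal O$, which surjects onto $A/\mathfrak i$ and $A/\mathfrak m_A^N$. By the theorems of Krull and Chevalley, the image of $A$ in a large infinitesimal neighbourhood of $\{z,z'\}$ in $\operatorname{Spec}A[1/p]$ will do.

Put $\mathfrak g=\mathfrak{sl}_2(\mathfrak iB/\varpi^b\mathfrak iB)$. Its Tate dual $\mathfrak g^*$ is a finite submodule of $W$, and the kernel of $H^1(\mathfrak g^*)\to H^1(W)$ is killed by $2\pi$. By Chebotarev, choose $Q_N$ with Frobenius elements $\sigma_v$ sufficiently close to the $g_i$. Then (4) holds, and the classes in $H^1(G_{F,S},\mathfrak g^*)$ satisfying (3.3.3) for all $\gamma=\sigma_v$ are killed by $\varpi^{b-1}$.

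**The iteration.** Call a local lift over a quotient of $B/\varpi^{2N}\mathfrak iB$ *allowed* if it has determinant $\epsilon^{-1}$ and has the following form. At $v\in S_0$ it is conjugate to $\rho_v$. At $v\in Q_N$ it is tame, and the images of $\sigma_v,\tau_v$ satisfy $\tau_v=\exp(c_v\sigma_v^\natural)$ with $c_v\in\varpi^{j_0-b}\mathfrak iB$. Allowed lifts can always be lifted further within this range.

Let $j_0\le j\le N$. Suppose that $\varrho_j$ is a representation of $G_{F,S_0\cup Q_N}$ over $B/\varpi^j\mathfrak iB$, with determinant $\epsilon^{-1}$, which is locally allowed and congruent to $\varrho$ modulo $\varpi^{j_0-b}\mathfrak i$. We start with $\varrho_{j_0}=\varrho$.

Modifying an allowed lift in its last $b$ digits by a cocycle $\xi$ with values in $\mathfrak g$ gives an allowed lift in two cases: if $v\in S_0$ and $\xi$ is a coboundary, and if $v\in Q_N$ and $\xi(\tau_v)$ is a multiple of $\sigma_v^\natural$. In the second case we use that $\varpi^b$ divides $c_v$.

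The obstruction to an allowed global lift of $\varrho_j$ to precision $j+b$ lies in $H^2$ of the Selmer complex of $\mathfrak g$ with these local conditions (see [ACC+, §6.2.22]). By Poitou–Tate duality this group is dual to the group of classes in $H^1(G_{F,S_0},\mathfrak g^*)$ satisfying (3.3.3) at the $\sigma_v$. It is therefore killed by $\varpi^{b-1}$.

But $\varpi^{b-1}$ times this obstruction is the obstruction to lifting $\varrho_j\bmod\varpi^{j-b+1}\mathfrak i$ to precision $j+1$. So $\varrho_{j+1}$ exists. We take $\rho_N=\varrho_N\bmod\mathfrak m_A^N$.

Since $\varrho_N(\sigma_v)\equiv\varrho(g_0)\bmod\varpi^{e+1}$, Hensel's lemma puts the eigenvalues of a lift of $\varrho_N(\sigma_v)$ in $B$. The value of $\delta$ on its symmetric power is a unit multiple of $\delta_0$. This defines $X_i$ and $y$, and the eigenvalues of $\tau_v$ define $w_i\in\mathfrak iB$. Conditions (1) and (3) follow. Condition (2) holds because each $\rho_v$, for $v|p$, is a reduced flat family of semistable representations with weights $\{0,1\}$. ∎

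### 3.4. Ultrapatching and the proof of Theorem 3.1.1

Take $S\supset S_0$ and $p_0$ as in §2.1. Choose a good level $K$, Iwahori above $p$ and hyperspecial outside $S$, with $(\Pi^\infty)^K\ne0$. Let $\mathfrak m$ be the maximal ideal attached to $\Pi$, and put $l_0=m[F^+:\mathbf Q]-1$.

Choose the $\gamma_i$ so that $g$ has a non-zero eigenvalue on $\Pi$. This is possible for two reasons. The representation $r\oplus r^{c,\vee}\epsilon^{1-2m}$ spans $M_m\times M_m$, which does not satisfy the standard identity of degree $2m-2$. Moreover, ratios of its Frobenius eigenvalues above $p_0$ have absolute value $1$ or $p_0^{\pm m}$, so $\Delta$ does not vanish. We apply §2 with $S\cup Q_N\cup Q_N^c$ in place of $S$; the eigenvalue of $g$ does not depend on $N$.

Fix a non-principal ultrafilter on the integers $N$. Let $\Lambda$ be the completion of $\Lambda_1^{\otimes h}$ at the ideal $\mathfrak n$ generated by $\varpi$ and all $X_i-1,y,w_i$. Then $\Lambda[1/p]$ is regular of dimension $2mh$.

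Let $\Gamma_N$ be the largest quotient of $G_{F,S\cup Q_N}$ in which $\ker\bar\rho$ has pro-$p$ image. Its number of generators is bounded independently of $N$. So there are surjections $\Gamma\to\Gamma_N$, where $\Gamma$ is the free profinite product of the $G_{F_v}$ for $v|p$ and a free group of finite rank. We take them to be the natural maps on the $G_{F_v}$, and to send designated generators to the $\sigma_v,\tau_v$.

The pullback of $\det\bar r$ to $\Gamma$, as a determinant in the sense of [Ch], is the same for almost all $N$. Let $\mathcal P$ be its universal deformation ring, which is Noetherian. Call a quotient of $\mathcal P\widehat\otimes\Lambda$ *admissible* if:

- it satisfies the trace relations of Proposition 3.3.2(3); and
- over each of its finite quotients, for almost all $N$, the determinant factors through $\Gamma_N$ and has semistable trace.

The image of $\mathcal P\widehat\otimes\Lambda$ in a product of two admissible quotients is admissible. The ultralimit of the data in Proposition 3.3.2 is a map $\mathcal P\widehat\otimes\Lambda\to A$ with admissible image. Let $x,x'$ be the points induced by $z,z'$.

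**Lemma 3.4.1.** *If $R$ is admissible and $x\in\operatorname{Spec}R$, then $R_x$ has embedding dimension at most $mh-l_0$.*

*Proof.* The $X_i$ are distinct at $x$, so by the trace relations a tangent vector is determined by its restriction to $\mathcal P$. The representation of $\Gamma$ at $x$ is absolutely irreducible. So the tangent vector is given by a class $\xi\in H^1(\Gamma,\operatorname{ad}r)[1/p]$, which we scale to be integral.

For each $M$ and almost all $N$, the deformed trace modulo $\varpi^M$ factors through $\Gamma_N$. The image of $r$ spans a lattice in $M_m$. So, after multiplying $\xi$ by a fixed power of $\varpi$, the cocycle itself factors through $\Gamma_N$ modulo $\varpi^M$.

The image of $r\oplus r^{c,\vee}\epsilon^{1-2m}$ also spans a lattice in $M_m\times M_m$. Hence the deformation modulo $\varpi^{M-O(1)}$ is a subquotient of the span of the translates of $\tilde\tau$. Liu's theorem [Li] states that a lattice is semistable if all its finite quotients are subquotients of semistable lattices with weights in a fixed interval. Thus $\xi$ lies in $H^1_g(F_v,\operatorname{ad}r)$ for $v|p$, and $H^1_g=H^1_f$ by purity.

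Therefore $s$ independent tangent vectors span a submodule of length $sM-O(1)$ in the Selmer group of $\operatorname{ad}r/\varpi^M$ over $G_{F,S\cup Q_N}$, with the condition $H^1_f$ above $p$ and no other conditions. The dual Selmer group is bounded, by Proposition 3.3.2(4).

We apply the Greenberg–Wiles formula. Each place of $Q_N$ contributes $mM+O(1)$, and by purity the places of $S$ prime to $p$ contribute $O(1)$. The length of the Selmer group is thus
$$M\big(1+mh+m(m-1)[F^+:\mathbf Q]-m^2[F^+:\mathbf Q]\big)+O(1)=M(mh-l_0)+O(1).$$
Letting $M$ grow gives $s\le mh-l_0$. ∎

*Proof of Theorem 3.1.1.* Let $C_N$ be the complex computing the homology of $\mathrm{GL}_m(F)$ with coefficients in
$$\mathcal O[\mathrm{GL}_m(\mathbf A_F^{\infty,Q_N})/K^{Q_N}]\otimes\bigotimes_{v\in Q_N}\mathcal L_v.$$
If each $\mathcal L_v$ is replaced by $\mathcal K$ or by $\mathcal I_1$, we get the homology of $X_K$ or of $X_{K_1(Q_N)}$, respectively.

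Let $s$ be an $\mathcal O$-point of $\Lambda$ at which all the $w_i$ vanish, and let $M\le N$. Lemma 3.2.1(2) identifies $C_N\otimes_s^{\mathbf L}\mathcal O/\varpi^M$ with the Koszul complex of the $mh$ operators $T_{v,i}-s(T_{v,i})$ acting on the chains of $X_K$. So there is a Hecke-equivariant spectral sequence
$$H_a(X_K,\mathcal O/\varpi^M)\otimes\wedge^b\mathcal O^{mh}\Rightarrow H_{a+b}(C_N\otimes_s^{\mathbf L}\mathcal O/\varpi^M).\tag{3.4.2}$$

Taking $M=1$, we see that the complexes $(C_N\otimes^{\mathbf L}\Lambda/\mathfrak n^j)_{\mathfrak m}$ have minimal free models of bounded size. As in [ACC+, §6.4], they patch to a perfect complex $C_\infty$ over $\Lambda$. The Hecke algebras away from $S\cup Q_N$ patch to a finite $\Lambda$-algebra $T_\infty\subset\operatorname{End}_{\mathbf D(\Lambda)}(C_\infty)$. All terms of (3.4.2) have order bounded independently of $N$, so it passes to the limit.

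Let $s$ be the point under $x$. The eigensystem of $\Pi$ occurs in $H_*(X_K,\mathcal O)[1/p]$ in exactly $l_0+1$ consecutive degrees, by strong multiplicity one and the proof of [ACC+, Theorem 2.4.10]. Its lowest term survives in (3.4.2), so it defines a point of $T_\infty$, which we also call $x$. The fibre at $s$ of the corresponding summand of $C_\infty\otimes\widehat\Lambda_s$ lies in $l_0+mh+1$ consecutive degrees. By [CG, Lemma 6.2],
$$\dim(T_\infty)_x\ge2mh-(l_0+mh)=mh-l_0.\tag{3.4.3}$$

Let $T'$ be the image of $T_\infty$ in the reduced quotient of $(T_\infty)_x$. We claim that $T'$ is an admissible quotient of $\mathcal P\widehat\otimes\Lambda$.

By [He, Theorem 1.6], the Hecke algebra of $H^*(X_{K_1(Q_N)},\mathcal O/\varpi^N)_{\mathfrak m}$ carries a determinant of $G_{F,S\cup Q_N}$, modulo a nilpotent ideal of bounded exponent. This holds for every maximal ideal, and the determinant is compatible with the Bernstein centre at every place outside $S$. At $v\in Q_N$, the characteristic polynomial of $\gamma$ is therefore $\prod_i(X-t_{v,i}(\gamma))$.

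Let $\mathfrak b_N$ be the ideal of Hecke operators generated by $J$ and the kernel of the map to this quotient. By Proposition 2.1.1, a bounded power of $g\mathfrak b_N$ kills this cohomology. A bounded power then kills the chain complex in the derived category of modules over the diamond operators, and so also the homology of its derived tensor product with $\Lambda/\mathfrak n^j$ over the rings $\mathcal T$. By Lemma 3.2.1(1), a power of $\varpi g\mathfrak b_N$ which is independent of $N$ and $j$ kills $(C_N\otimes^{\mathbf L}\Lambda/\mathfrak n^j)_{\mathfrak m}$.

Since $\varpi g$ is a unit at $x$, the limit of the ideals $\mathfrak b_N$ vanishes in $T'$. So every finite quotient of $T'$ carries, for almost all $N$, a determinant of $\Gamma_N$ with semistable trace. Its coefficients generate that quotient over $\Lambda$. This proves the claim.

Let $R$ be the image of $\mathcal P\widehat\otimes\Lambda$ in $T'\times A$. By Lemma 3.4.1 and (3.4.3), $R_x$ is regular and equals $T'_x$. The kernel of $R\to T'$ thus vanishes in $A_z$, and hence in the domain $A$. So $x'$ is a point of $T_\infty$.

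Let $s'$ be the point of $\Lambda$ under $x'$; all the $w_i$ vanish there. By Nakayama's lemma, $x'$ lies in the support of the homology of the fibre of $C_\infty$ at $s'$. By (3.4.2), the eigensystem of $r'$ occurs in $H^*(X_K,\mathcal O)[1/p]$. As $r'$ is irreducible, it belongs to a cusp form, by the proof of [ACC+, Theorem 2.4.10]. ∎

### 3.5. The proof of Theorem 3.1.2

We use two lifting theorems. The first, [ACC+, Theorem 6.1.2], gives the automorphy of an ordinary $r'$ congruent to $r_\iota(\Pi)$ when $\Pi$ is $\iota$-ordinary. The second, [BCGNT, Theorem 3.2.1], gives it when $r'$ is crystalline of weight $0$, $\Pi$ has weight $0$ and is unramified above $p$, and $r,r'$ lie on a common component of the crystalline lifting ring at each $v|p$.

Both apply when $p>m$, $\bar r$ is absolutely irreducible and decomposed generic, $\bar r(G_{F(\zeta_p)})$ is enormous, and

$(*)$ some element of $G_F-G_{F(\zeta_p)}$ has scalar image under $\bar r$.

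The conditions on $\Pi$ hold by §1.2. The condition on components holds by the results of [Ki1] and [Ge] quoted above. The residual conditions other than $(*)$ hold by [ACC+, Lemmas 7.1.4 and 7.1.6(3)].

We cannot arrange $(*)$. Instead we adjoin $\zeta_p$ to $F$, and show that both theorems remain true in that case. They rest on the patching argument of [ACC+, §6], where $(*)$ is used at two points.

*Counting generators.* In [ACC+, Proposition 6.2.24], the number of generators involves the difference $h^1_{\mathcal S_Q^\perp,T}(\operatorname{ad}\bar r(1))-h^0(\operatorname{ad}\bar r(1))$. Under $(*)$ both terms are made zero. When $\zeta_p\in F$, the second term is $1$. The proof of [ACC+, Lemma 6.2.31] still kills every trace zero class, and every scalar class which is non-zero on $G_{F(\mu_{p^\infty})}$. This leaves exactly the line inflated from $\operatorname{Gal}(F(\mu_{p^\infty})/F)$. So the difference is again zero.

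*Neatness.* Hypothesis $(*)$ supplies two unobstructed auxiliary places, which serve only to make the level neat, so that the complexes are perfect. We omit them. Instead we add two places of distinct residue characteristics to the set $R$ of places of Iwahori level, and use the following lemma.

**Lemma 3.5.1.** *Suppose that $\zeta_p\in F$ and $p>m$. Let $K'$ be a good normal subgroup of an open compact subgroup $K$, with abelian quotient and $(K')^S=K^S$. Let $\mu$ be the group of roots of unity in $F^\times\cap K$, and put $\Theta=K/\mu K'$. If $\mathfrak m$ is non-Eisenstein, then $R\Gamma(X_{K'},\mathcal O)_{\mathfrak m}$ is perfect over $\mathcal O[\Theta]$.*

*Proof.* By Chouinard's theorem it suffices to treat $C=R\Gamma(X_{K'},k)_{\mathfrak m}$ over $k[D]$, for each non-trivial elementary abelian $p$-subgroup $D\subset\Theta$. By induction, $C$ is perfect over the proper subgroups of $D$. Its Tate cohomology is then obtained from $H^*(D,C)$ by inverting the Bocksteins of the non-zero characters of $D$. By the localization theorem, this operation on equivariant cohomology, with or without compact supports, replaces $X_{K'}$ by the fixed locus $X_{K'}^D$.

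A component of the fixed locus is a locally symmetric space for the centralizer of a non-scalar finite abelian $p$-subgroup of $\mathrm{GL}_m(F)$. As $\zeta_p\in F$ and $p>m$, this subgroup is diagonalizable over $F$, and its centralizer is a proper Levi subgroup. The component is thus a product with $\mathbf R$, so its map $H_c^*\to H^*$ is zero. On the other hand, $R\Gamma_c(X_{K'})\to R\Gamma(X_{K'})$ is an isomorphism at $\mathfrak m$ [NT3, Theorem 4.2]. So the Tate cohomology of $C$ vanishes. ∎

Choose the Taylor–Wiles places with $q_v\equiv1\bmod p^N\#\mu_{p^\infty}(F)$, and use diamond operators modulo $p^N$-th powers, so that $\mu$ has trivial image among them. Choose the distinct characters $\chi_{v,i}$, for $v\in R$, with $\prod_i\chi_{v,i}=1$. In the ordinary case, $\mu$ acts trivially on the relevant component of weight space, since that component contains the trivial weight.

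Now take $K'$ to be pro-$v$ Iwahori at each $v\in R$. This group is neat, by [ACC+, Lemma 6.5.2]. Form the complexes to be patched by derived tensor product over $\mathcal O[\Theta]$, using the character $1$ or $\chi$ at $R$. By the lemma they are perfect, and they agree modulo $\varpi$. The control isomorphisms, and local-global compatibility up to nilpotent ideals of bounded exponent, are inherited from level $K'$. Their rational cohomology is the usual one. These are the inputs to [ACC+, §§6.3–6.4], so the remainder of both proofs is unchanged. (For $\mathrm{PGL}_2$, non-neat levels are treated in [AKT].) ∎

## 4. Compatible systems from cyclic covers

### 4.1. Preliminaries

Let $Y\to C$ be a cyclic cover $y^N=f$ over a field containing $\mu_N$, and let $\chi$ be a faithful character of its group. The space $H^1(Y)_\chi$ is the compactly supported cohomology of a Kummer sheaf on the complement of the branch locus. Passing to the Grothendieck group, we see that its semisimplified reduction at a prime above $l$ depends only on the branch locus and the prime-to-$l$ part of that sheaf.

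At a place of residue characteristic $l$, choose an equivariant semistable model of $Y$ which separates the ramification points. Let $\overline Y\to\overline C$ be the map on special fibres, and let $U\subset\overline C$ be the locus over which the action is free. We use two standard facts.

- $H^1(Y)_\chi$ is toric if and only if $\chi$ occurs in $H^1$ of the dual graph of $\overline Y$.
- It is ordinary if and only if $H^1_{\text{ét}}(\overline Y,\overline{\mathbf Q}_l)_\chi=H^1_c(U,\chi)$ is non-zero.

Suppose that $D$ is a component meeting $U$, and that the tube of a point of $D$ is a disc. We make two observations.

(a) If the disc contains no branch point, then the cover splits over it, by purity of the branch locus.

(b) The sum of the exponents of the branch points in the disc has trivial $l$-primary part. Indeed, if $l^i\|N$, then the reduction of $f$ on $D$ is an $l^i$-th power, because it becomes one in a separable extension.

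### 4.2. Hypergeometric systems

Let $a,b\in\mathbf Q/\mathbf Z$ be non-zero and let $t\in F-\{0,1\}$. Let $\mathcal H(a,b;t)$ be the $H^1$ of the Kummer sheaf
$$x^a(x-t)^{-a}(1-x)^{-b}$$
on $\mathbf P^1-\{0,t,1,\infty\}$. It is defined over a cyclotomic extension of $F$. For each Galois conjugate of $(a,b)$, the fractional parts of the four exponents add up to $2$. So the Hodge numbers are $(1,1)$, and $\mathcal H(a,b;t)$ is a geometric system. As $t$ varies, it is the irreducible local system of ${}_2F_1(a,b;1;t)$.

Let $v$ have residue characteristic $l$, and normalize $v(l)=1$. Put $\theta(a)=i+\frac1{l-1}$ if the $l$-primary part of $a$ has order $l^i>1$, and $\theta(a)=0$ otherwise. If $\theta(a)>0$, the series $(1-x)^a$ converges exactly for $v(x)>\theta(a)$.

**Lemma 4.2.1.** *If $v(t)>\theta(a)+\theta(b)$, then $\mathcal H(a,b;t)$ is toric at $v$. If $a\ne\pm b$, then the converse holds. If moreover $l$ divides the orders of both $a$ and $b$, then the system is ordinary at $v$ if and only if $v(t)\ge\theta(a)+\theta(b)$.*

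*Proof.* A node in $U$ which separates branch points gives a cycle of character $\chi$, by Mayer–Vietoris. A node in $U$ which does not separate them bounds a disc over which the cover splits, and contributes nothing.

The exponents on one side of a node in $U$ add up to zero. If $a\neq\pm b$, a separating node in $U$ must therefore separate $\{0,t\}$ from $\{1,\infty\}$. Such a node exists exactly when $(1-t/x)^{-a}(1-x)^{-b}$ is single valued on an annulus inside $0<v(x)<v(t)$. Units on an annulus factor uniquely into positive and negative parts, so this means that both series converge there. This proves the first two assertions.

For the last, let $U'$ be a connected component of $U$. Its closure is a tree of projective lines. By (a) and (b), its boundary points partition the four branch points into sets of size at least two. We compute $H^*_c(U',\bar\chi)$, where $\bar\chi$ is the prime-to-$l$ part of $\chi$, with coefficients in characteristic $l$.

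With one boundary point, $\bar\chi$ is trivial and the cohomology vanishes. With two boundary points at which $\bar\chi$ is ramified, both lie on one component, and the cohomology again vanishes because the tame cover has genus zero. With two boundary points at which $\bar\chi$ is unramified, we get a line in degree one, which lifts to characteristic zero.

The last case occurs exactly when the cover has étale reduction on some circle $v(x)=\varsigma$ with $0<\varsigma<v(t)$. An étale $\mathbf Z/l^i$-torsor on $\mathbf G_m$ in characteristic $l$ is a sum of torsors on $\mathbf P^1-\{\infty\}$ and $\mathbf P^1-\{0\}$. By unique factorization, each of the two factors must then have étale reduction on its closed disc. This means that $\varsigma\ge\theta(b)$ and $v(t)-\varsigma\ge\theta(a)$. ∎

**Lemma 4.2.2.** *Let $p$ be a large prime which splits completely in $F$, and suppose that $t$ and $1-t$ are units above $p$. There are $\alpha,\beta\in\mathbf Q/\mathbf Z$ of $p$-power order, with $\alpha,\beta,\alpha\pm\beta$ non-zero, such that $\mathcal H(a+\alpha,b+\beta;t)$ is strongly irreducible whenever the orders of $a$ and $b$ divide $\#\mu(F)$.*

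*Proof.* Fix $v|p$. We take $\alpha=c/p^i$ and $\beta=1/p^i$, and put $u=x/(x-t)$ and $f=u^c/(1-x)$. The critical points $x_\pm$ of $f$ satisfy
$$x^2+(c-1)tx-ct=0.$$
The discriminant is a separable quadratic polynomial in $c$ modulo $v$. So we can choose $c\not\equiv0,\pm1\bmod p$ for which it is a non-square.

Put $s=f(x_+)/f(x_-)$. As $c$ varies $p$-adically, $\log_ps$ has derivative $\log_p(u(x_+)/u(x_-))$. This is not identically zero, because the product of the $u(x_\pm)$ is $1/(1-t)$ while their sum is not constant. So we may choose $c\in\mathbf Z$ such that $s$ is not a root of unity. For large $i$, the Kummer character of $s^{1/p^i}$ is then ramified over $\mathbf Q_{p^2}(\mu_{p^i})$.

Take $\lambda\nmid p$, and compute the nearby cycles of our sheaf on the smooth model of $\mathbf P^1$ at $v$. Near a point other than $\bar x_\pm$, the cover is obtained, étale locally, by extracting a root of a coordinate function. It has a smooth model with a single point above the given one, so the nearby cycles vanish.

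Near $x_\pm$ we can write $f=f(x_\pm)(1+w^2)$ for a coordinate $w$. So the two stalks are twists of the same representation of inertia by the Kummer characters of $f(x_\pm)$. Each is a line, and Frobenius exchanges them. Thus $\rho_\lambda$ is absolutely irreducible, and its image contains an element whose eigenvalues have ratio $\zeta_p$.

Suppose that the system is not strongly irreducible. Then it is induced from a quadratic extension [ACC+, Lemma 7.1.2]. By Faltings' theorem, the abelian variety acquires multiplication by a quadratic algebra $L$ over the cyclotomic coefficient field $M$. The element just found lies in $L\otimes_MM_\lambda$, and forces this algebra to be split. This holds for all $\lambda\nmid p$, so $L=M\times M$.

The two factors have complementary CM types. They cannot be exchanged by Galois, since the base field contains $M$. This contradicts irreducibility. ∎

### 4.3. Covers of an elliptic curve

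By Lemma 4.2.1, the systems in Lemma 4.2.2 are non-ordinary above $p$. The following $p$–$q$ switch compares them with elliptic curves.

**Proposition 4.3.1.** *Let $E/F$ be an elliptic curve, and let $p,q>2n+3$ be primes such that $p$ is a primitive root modulo $q$. Suppose that $E$ has good ordinary reduction above $pq$, and that the images of $G_{\widetilde F}$ on $E[p]$ and $E[q]$ contain $\mathrm{SL}_2$. Let $\mathcal R$ be a geometric system over a solvable CM extension of $F$. Suppose that some $p$-adic member of $\mathcal R$ is non-ordinary at all $v|p$ and reduces to a twist of $E[p]$. Then $\mathbf A(E)\Leftrightarrow\mathbf A(\mathcal R)$.*

*Proof.* Put $N=pq$. For $R\in E-E[2N]$, put $P=NR$, and choose $f$ with divisor
$$(P)-(-P)-N(R)+N(-R).$$
For $d\in\{p,q,pq\}$, let $\mathcal B_d$ be the $\chi$-part of $H^1$ of the curve $y^d=f$. It has Hodge numbers $(1,1)$, so is a geometric system.

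We are free to replace $E$ by a quadratic twist, so it is enough that $x(R)$ lie in the base field. By §4.1, once $\mu_{pq}$ has been adjoined, there are congruences up to twist
$$E\equiv_q\mathcal B_q\equiv_p\mathcal B_{pq}\equiv_q\mathcal B_p\equiv_p\mathcal R.$$
We shall choose $x(R)$ so that Theorem 3.1.2 applies to each of them.

*Places above $q$.* As $R$ tends to $T\in E[2N]$, the base degenerates to $E\cup\mathbf P^1$, with both branch points on $\mathbf P^1$. The cover is unramified at the node, and over $E$ it is the étale cover defined by $(2N/d)T$. The limit of $\mathcal B_d$ is therefore toric if $(2N/d)T\ne0$, and is $H^1(E)$ otherwise.

Take $T$ of order $N$, and take $R$ close to $T$ at each $v|q$. The curves then have the same stable reductions as their limits. So all three systems $\mathcal B_d$ are toric at $v$.

*Places above $p$.* Consider the family of curves $y^q=f$ in characteristic $p$, parametrized by $pR$. At the boundary, its generalized Jacobians have ordinary abelian parts, and some of them have a toric part. If every fibre were ordinary, the Hasse invariant would trivialize a power of the Hodge bundle. This is impossible, because that bundle has positive degree [FC, Proposition V.2.2].

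So some smooth fibre is not ordinary. The non-trivial characters $\chi$ are conjugate over $\mathbf Q_p$, so none of them occurs in the $p$-adic étale cohomology of this fibre. At each $v|p$, let $R$ reduce to the corresponding point. Then $\mathcal B_q$ is non-ordinary at $v$.

For this choice, $P$ and $-P$ have distinct reductions. If $p|d$, observation (b) shows that the genus one component of $\overline C$ does not meet $U$. By (a) and (b), each component of $U$ is then a tree with a single boundary point. So $\mathcal B_p$ and $\mathcal B_{pq}$ are non-ordinary too.

*Residual images.* Let $\{d,l\}=\{p,q\}$. The twisted homology of the torus minus $\pm P$, modulo $l$, is spanned by three straight arcs from $P$ to $-P$ whose complement is a disc. Shrinking such an arc is one of the above degenerations. By the Picard–Lefschetz formula, its monodromy is a transvection along the arc, and this transvection is non-trivial whenever the class of the arc is non-zero.

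So the geometric monodromy of $\mathcal B_d$ modulo $l$ contains, up to scalars, two transvections with different axes. By Dickson's theorem it contains a conjugate of $\mathrm{SL}_2(\mathbf F_l)$.

After a solvable base change, the local conditions on $x(R)$ are non-empty and open. Hilbert irreducibility with weak approximation gives a value satisfying them for which the two residual images remain large on $G_{\widetilde F}$. ∎

## 5. Proof of the main automorphy theorem

### 5.1. Moving the parameter

For $t\ne0,1$, let $E_t$ be the curve $y^2+xy+\frac t{27}y=x^3$, on which $(0,0)$ has order $3$. The following classical relations hold up to twist:
$$\mathcal H(a,-a;t)\sim\mathcal H(a,-a;1-t),\qquad\mathcal H(a,b;t)\sim\mathcal H(a,-b;\tfrac t{t-1}),$$
$$\mathcal H(a,-a;t)\sim\mathcal H(\tfrac a2,\tfrac{1-a}2;4t(1-t)),$$
$$H^1(E)\sim\mathcal H(\tfrac1{12},\tfrac5{12};1728/j(E)),\qquad H^1(E_t)\sim\mathcal H(\tfrac13,\tfrac23;t).$$
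They hold for the complex local systems. Since these are irreducible, Schur's lemma gives them for the Galois representations.

Suppose that we are given finitely many values of $t$, finitely many integers $\nu\ge0$, and finitely many elliptic curves without complex multiplication. Adjoin the $3\cdot2^\nu$-th roots of unity to $F$. Choose large primes $q$, and then $p$, which split completely in $F$, such that:

- Proposition 4.3.1 applies to the given curves;
- all $t$ and $1-t$ are units above $p$;
- each strongly irreducible $\mathcal H(a,b;t)$ with $a,b$ of order $3\cdot2^\nu$ satisfies the image condition of Theorem 3.1.2 at $p$.

This is possible by Chebotarev, by [ACC+, Lemma 7.1.3], and because supersingular places have density zero.

For each $t$, fix $\alpha,\beta$ as in Lemma 4.2.2. For $a,b$ of order $3\cdot2^\nu$, let $\mathbf A_\nu(t)$ denote the assertion $\mathbf A(\mathcal H(a+\alpha,b+\beta;t))$. By Lemma 4.2.1 and Theorem 3.1.1, applied at the primes $2$ and $3$, its truth does not depend on the choice of $a,b$.

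**Lemma 5.1.1.** *Whenever the parameters involved belong to the given collection, the following hold.*

1. *$\mathbf A_\nu(t)\Leftrightarrow\mathbf A_\nu(1-t)\Leftrightarrow\mathbf A_\nu(t/(t-1))$.*
2. *If $\nu\ge1$, then $\mathbf A_\nu(t)\Leftrightarrow\mathbf A_{\nu+1}(4t(1-t))$.*
3. *If $v(t)>2\nu+2$ for all $v|2$, then $\mathbf A_\nu(t)\Leftrightarrow\mathbf A_0(t)$.*
4. *$\mathbf A(E)\Leftrightarrow\mathbf A_2(1728/j(E))$ and $\mathbf A(E_t)\Leftrightarrow\mathbf A_0(t)$.*

*Proof.* In (1) and (2), choose $a,b$ so that the two systems obtained by omitting $\alpha,\beta$ are twists of a single system $\mathcal H_0$. The two given systems are then congruent modulo $p$ up to twist, and both are non-ordinary above $p$.

If $\mathcal H_0$ is strongly irreducible, apply Theorem 3.1.2. Otherwise $\mathcal H_0$ is nowhere toric. By Lemma 4.2.1 the same is true of the two given systems, so Theorem 3.1.1 applies.

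In (3), the systems are congruent modulo $2$, are both toric above $2$, and are toric at the same odd places. So Theorem 3.1.1 applies. Part (4) is Proposition 4.3.1. ∎

**Corollary 5.1.2.** *If $t'$ lies in the orbit of $t$ under $t\mapsto1-t$ and $t\mapsto1/t$, and neither $E_t$ nor $E_{t'}$ has complex multiplication, then $\mathbf A(E_t)\Leftrightarrow\mathbf A(E_{t'})$.*

**Proposition 5.1.3.** *If $E/F$ has no complex multiplication, then there is $t\in F-\{0,1\}$ such that $E_t$ has no complex multiplication and $\mathbf A(E)\Leftrightarrow\mathbf A(E_t)$.*

*Proof.* Start from $(\nu,t)=(2,1728/j(E))$. It suffices to reach, by the operations in (1) and (2), a pair with $v(t)>2\nu+2$ for all $v|2$. Then $E_t$ is toric above $2$, and we apply Lemma 5.1.1 to the finitely many parameters encountered.

Put $\phi(t)=4t(1-t)$. We first make $t$ integral above $2$. If the value $t=\frac12$ ever occurs, inversion achieves this at once.

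Call $v|2$ *settled* if $v(t)\ge2$, or $v(1-t)\ge2$, or $v(t)\le-2$. The operations preserve this property, and $\phi$ settles every $v$ with $v(t)\ge0$. Inverting $t$ when necessary, we can therefore settle the places one at a time. After one more application of $\phi$, we have $|v(t)|\ge2$ for all $v|2$. Then $t/(t-1)$ is integral above $2$.

Once $t$ is integral, two applications of $\phi$ and an inversion give $v(t)\le-4$ for all $v|2$. Each further application of $\phi$ doubles $-v(t)-2$, while increasing $\nu$ only by one. Repeat this sufficiently often, and invert. ∎

### 5.2. The main proof

*Proof of Theorem 1.0.1.* By solvable descent we may assume that $\zeta_{12}\in F$. Put $s=t/(t-1)$, and write $E(s)=E_t$. Then
$$j(E(s))=-27(s-1)(s-9)^3/s^3.$$
At $v\nmid3$, the curve is toric exactly when $v(s)\ne0$. At $v|3$, with $v(3)=1$, it is toric exactly when $|v(s)|>3$, and ordinary exactly when $|v(s)|\ge3$.

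From now on we exclude $s=0,1$ and the finitely many $s$ in a given number field for which $E(s)$ has complex multiplication. Write $s\approx s'$ if $\mathbf A(E(s))\Leftrightarrow\mathbf A(E(s'))$.

All the curves $E(s)$ have the same semisimplified representation modulo $3$. So Theorem 3.1.1 gives $s\approx s'$ whenever their $3$-adic representations have the same types. In particular $s\approx us$ for every unit $u$. By Corollary 5.1.2, we also have $s\approx1-s$ and $s\approx1/s$. Hence, for each unit $u$ and all but finitely many $s$,
$$s\approx-s/u\approx1+s/u\approx s+u.$$

Every element of $\mathcal O_F=\mathcal O_{F^+}[\zeta_{12}]$ is a sum of units in a solvable CM extension. Indeed, a totally real algebraic integer can be written as $u-u^{-1}$, with $u$ a totally real unit. So for each $c\in\mathcal O_F$, we have $s\approx s+c$ for all but finitely many $s\in F$. Since $\mathcal O_F$ has rank at least two, it follows that all but finitely many elements of any coset $s+\mathcal O_F$ are equivalent to each other.

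This equivalence class contains $s$ itself. For if $\eta$ is a unit of infinite order which is $1$ modulo the denominator of $s$, then the elements $s\eta^i$ lie in the coset and are equivalent to $s$. Thus $s\approx s+c$ whenever $c\in\mathcal O_F$ and neither value is excluded.

Now take the parameter $s$ supplied by Proposition 5.1.3. Translate it so that $v(s)\le0$ for all $v|3$, invert it, and translate again so that it is a unit above $3$. Let $s'\in\mathcal O_F$ generate a positive power of the product of the primes occurring in $s$, adjusted by a unit so that it is not excluded. The curves $E(s)$ and $E(s')$ have the same types, so $s\approx s'$. In turn, $s'\approx s_0$ for all but finitely many $s_0\in\mathbf Z$.

By [FLS, Theorem 5], only finitely many $j$-invariants in $F^+$ belong to non-modular curves. So we may choose $s_0$ such that $E(s_0)$ is modular over $F^+$. By [NT2, Theorem A], its $n$-th symmetric power is automorphic over $F^+$, and hence over $F$. Thus $\mathbf A(E(s_0))$ holds, and so does $\mathbf A(E)$. ∎
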